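\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\q}{\mathfrak q}\newcommand{\dd}{\mathfrak d}\newcommand{\ee}{\mathfrak e}\newcommand{\m}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}\newcommand{\p}{\mathfrak p}\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\FF}{\mathfrak F}
\newcommand{\N}{\mathbf N}\newcommand{\K}{\mathbf K}\newcommand{\X}{\mathcal X}\newcommand{\PW}{\mathcal{PW}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\pl}{\,d\widehat\mu^{\mathrm{pl}}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Fix}{Fix}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
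\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The second term in the Weyl--Schanuel law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field and $n\ge2$. We count all cuspidal automorphic representations of $\GL_n$ over $F$ by analytic conductor, using an analytic weight such as $e^{-x}$ and a holomorphic normalization of the archimedean conductor. We show that the Weyl--Schanuel term $Q^{n+1}$ is followed by a negative second main term of order $Q^n\log Q$, or $Q^2\log^2Q$ when $n=2$. The conductor zeta function continues to $\Re s>n$ and is singular at $s=n$. The proof rests on a limit multiplicity estimate with the optimal exponent in the level, and on a trace Paley--Wiener theorem with sharp bounds for every archimedean type.
\end{abstract}
\maketitle

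The analytic conductor of Iwaniec and Sarnak \cite{IS} serves as a height on the universal family, the set of all cusp forms on $\GL_n$ over a number field. Brumley and Mili\'cevi\'c \cite{BM} conjectured that the number of its members of height at most $Q$ is asymptotic to an explicit multiple of $Q^{n+1}$. They proved this Weyl--Schanuel law, with relative error $O(1/\log Q)$, for $n\le2$, and for the subfamily that is spherical at infinity when $n\ge3$.

This article concerns what lies beyond the leading term. For every $n\ge2$ and every number field, with no restriction at infinity, we determine the true size of the error in a smoothed form of the law. It is smaller than the main term by almost a full power of $Q$, and its coefficient comes from counting the Eisenstein series induced from $\GL_1\times\GL_{n-1}$.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{A two-term Weyl--Schanuel law}
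Fix a number field $F$ of degree $d$. Let $\FF=\FF_n$ be the set of cuspidal automorphic representations of $\GL_n(\A_F)$ whose central character is trivial on the diagonal copy of $\R_{>0}$. For $\pi\in\FF$ let $\q_\pi$ be the arithmetic conductor. For $v\mid\infty$ write $L(s,\pi_v)=\prod_{j=1}^n\Gamma_{F_v}(s+\mu_{vj})$ and $d_v=[F_v:\R]$. Given $a\ge1$, put
\[
q(\pi_\infty)=\prod_{v,j}(1+|\mu_{vj}|)^{d_v},\qquad q_a(\pi_\infty)=\prod_{v,j}|a+\mu_{vj}|^{d_v}.
\]
Then $Q(\pi)=\N\q_\pi\,q(\pi_\infty)$ is the Iwaniec--Sarnak conductor. The variant $Q_a(\pi)=\N\q_\pi\,q_a(\pi_\infty)$ has the same order of magnitude, since $\Re\mu_{vj}>-\frac12$. Its advantage is that it is holomorphic in the spectral parameter, in a tube whose width grows with $a$.

For $0<\alpha\le1$ let $\mathscr W_\alpha$ be the set of functions $w$ holomorphic on the sector $\{x\neq0:|\arg x|\le\alpha\}$ and satisfying $w(x)\ll_N(1+|x|)^{-N}$ there, for all $N$. Their Mellin transforms satisfy $\widetilde w(s)\ll e^{-\alpha|\Im s|}$, locally uniformly in $\Re s>0$. For instance $e^{-x^k}\in\mathscr W_\alpha$ if $k\alpha<\pi/2$, and these weights tend to the sharp cutoff as $k\to\infty$.

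Put $b=2$ if $n=2$ and $b=1$ if $n\ge3$. The positive constants $\mathscr A$ and $\mathscr B$ below are defined in \S\ref{sec:const}.

\begin{theorem}\label{main}
Let $n\ge2$. There is $A=A(n,F)$ such that, whenever $a\alpha\ge A$, $w\in\mathscr W_\alpha$ and $Q\ge2$,
\[
\sum_{\pi\in\FF}w\Big(\frac{Q_a(\pi)}Q\Big)=\widetilde w(n+1)\,\mathscr A\,Q^{n+1}-\widetilde w(n)\,\mathscr B\,Q^n(\log Q)^b+O\big(Q^n(\log Q)^{b-1}\big).
\]
\end{theorem}

A power saving holds with no condition on $a$ or $\alpha$.

\begin{theorem}\label{zeta}
Let $n\ge1$, $a\ge1$ and $w\in\mathscr W_\alpha$. There is $\theta>0$ such that
\[
\sum_{\pi\in\FF}w\Big(\frac{Q_a(\pi)}Q\Big)=\widetilde w(n+1)\,\mathscr A\,Q^{n+1}+O(Q^{n+1-\theta}),
\]
and such that $Z(s)=\sum_{\pi\in\FF}Q_a(\pi)^{-s}$ continues to $\Re s>n+1-\theta$, its only pole being a simple one at $s=n+1$ with residue $\mathscr A$. If $a\ge A(n,F)$, then $Z(s)$ continues to $\Re s>n$ with no further pole. If moreover $n\ge2$, then $Z(\sigma)\sim-b!\,\mathscr B\,(\sigma-n)^{-b-1}$ as $\sigma\to n^+$.
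\end{theorem}

For the sharp cutoff we obtain the conjecture of \cite{BM} in full, together with a limit on what can be true of the remainder.

\begin{theorem}\label{sharp}
For all $n\ge1$,
\[
|\{\pi\in\FF:Q(\pi)\le Q\}|=\mathscr C(\FF)\,Q^{n+1}\big(1+O(1/\log Q)\big),
\]
where $\mathscr C(\FF)$ is the constant of \cite{BM}. If $n\ge2$ and $a\ge A$, then
\[
\liminf_{Q\to\infty}\frac{|\{\pi\in\FF:Q_a(\pi)\le Q\}|-\mathscr AQ^{n+1}/(n+1)}{Q^n(\log Q)^b}\le-\frac{\mathscr B}n .
\]
\end{theorem}

\subsection{Main auxiliary results}
Let $G_\infty^1$ be the norm one subgroup of $\GL_n(F_\infty)$, with a Haar measure and its Plancherel measure $\widehat\mu^{\rm pl}$. Give $\GL_n(\widehat{\mathcal O}_F)$ volume one, and let $v_n$ be the resulting volume of $\GL_n(F)\backslash\GL_n(\A_F)^1$. Define $\mathfrak M(\q)$ by
\[
\sum_\q\mathfrak M(\q)\N\q^{-s}=\zeta_F(s-n)/\zeta_F(s)^{n+1}.
\]
It is the Plancherel measure of the representations of $\GL_n(\A_f)$ of conductor $\q$ \cite[Lemma 6.3]{BM}, and $0\le\mathfrak M(\q)\le\N\q^n$.

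In \S\ref{sec:arch} we define a space $\PW_R$ of Paley--Wiener functions $h$ of type $R$ on the archimedean dual, and norms $\|h\|_k$. The norm $\|h\|_0$ is essentially that of $L^1(\widehat\mu^{\rm pl})$, and $\|h\|_k$ inserts the $k$-th power of the size of the spectral parameter. Put
\[
\mathcal N(\q,h)=\sum_{\q_\pi=\q}h(\pi_\infty),\qquad
\mathcal E(\q,h)=\frac1{2\pi}\sum_{\substack{\omega\in\FF_1,\ \pi'\in\FF_{n-1}\\ \q_\omega\q_{\pi'}=\q}}\int_\R h\big(\omega_\infty|\cdot|^{\frac{i(n-1)t}n}\boxplus\pi'_\infty|\det|^{-\frac{it}n}\big)\,dt .
\]

\begin{theorem}\label{ELM}
There is $C=C(n,F)$ such that the following hold for all $\epsilon>0$, $R\ge1$, $h\in\PW_R$ and all integral ideals $\q$.
\begin{enumerate}
\item For $n\ge1$,
\[
\mathcal N(\q,h)=v_n\mathfrak M(\q)\int h\pl+O_\epsilon\big(e^{CR}\N\q^{n-1+\epsilon}\|h\|_\epsilon\big).
\]
\item For $n\ge2$, with $c_2=\frac34$ and $c_n=1$ for $n\ge3$,
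\[
\mathcal N(\q,h)=v_n\mathfrak M(\q)\int h\pl-c_n\,\mathcal E(\q,h)\log\N\q+O_\epsilon\big(e^{CR}\varrho(\q)\|h\|_\epsilon\big).
\]
Here $\varrho\ge0$ does not depend on $h$ or $R$, and
\begin{equation}\label{negl}
\sum_{\N\q\le X}\varrho(\q)\ll X^n(\log2X)^{b-1}.
\end{equation}
\end{enumerate}
\end{theorem}

Part (1) is a version of Property (ELM) of \cite{BM}. There the saving in the level is an unspecified power, and the property is proved for $n\le2$ and in the spherical case. Part (2) shows that the exponent $n-1$ is optimal.

The spherical hypothesis in \cite{BM} comes from the lack of test functions of the right size. The following theorem supplies them. The norms in it are Sobolev norms of the Fourier algebra (\S\ref{sec:FA}), and $\|f\|_\infty\le\|f\|_{A,0}$.

\begin{theorem}\label{PW}
For $R\ge1$ and $h\in\PW_R$ there is $f\in C_c^\infty(G_\infty^1)$, supported in the ball of radius $CR$, whose traces on the standard modules are given by $h$, and such that $\|f\|_{A,k}\ll_ke^{C_kR}\|h\|_k$ for every even $k\ge0$.
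\end{theorem}

\subsection{On the two constants}\label{sec:const}
For $m\ge1$ and $t\in\R$ put $Z_m(s,t)=\sum_{\pi\in\FF_m}Q_a(\pi\otimes|\det|^{it})^{-s}$ and
\[
\mathscr R_m(t)=v_m\frac{\zeta_F^*(1)}{\zeta_F(m+1)^{m+1}}\int q_a(\pi_\infty\otimes|\det|^{it})^{-m-1}\pl(\pi_\infty),
\]
where $\zeta_F^*(1)$ is the residue of $\zeta_F$ and the integral is over the dual of $\GL_m(F_\infty)^1$. Then $\mathscr A=\mathscr R_n(0)$. With $q$ in place of $q_a$ this would be $(n+1)\mathscr C(\FF)$. The second constant is
\[
\mathscr B=\frac1{2\pi}\int_\R Z_1\big(n,\tfrac{n-1}nt\big)\mathscr R_{n-1}\big(-\tfrac tn\big)\,dt\quad(n\ge3),\qquad
\mathscr B=\frac3{8\pi}\int_\R\mathscr R_1\big(\tfrac t2\big)\mathscr R_1\big(-\tfrac t2\big)\,dt\quad(n=2).
\]
Thus for $n\ge3$ the second term is not a Plancherel volume: it involves the individual Hecke characters of $F$.

\subsection{Comments on earlier work and on what remains open}
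Counting laws by conductor are also known for quaternion algebras \cite{Le} and for tori \cite{Pe}. The idea of studying $Z(s)$ with an archimedean conductor that is holomorphic in a wide tube is due to Brumley, Lesesvre and Mili\'cevi\'c \cite{BLM}. They treat $n=1$, and $n=2$ over $\Q$, and in those cases they state a power saving for the sharp count. We neither use nor recover that statement. Our bounds for $Z(s)$ grow exponentially on vertical lines, which is why our weights are analytic.

We do not prove a power saving for the sharp count, or for the conductor $Q(\pi)$ itself. A relative error $o(1/\log Q)$ in Theorem \ref{sharp} would show that only a proportion $o(1/\log Q)$ of the family lies on any level set of the conductor. Our test functions have type $O(\log\N\q)$ and cannot resolve the spectrum that finely.

Without bounds, the existence of $f$ in Theorem \ref{PW} goes back to Clozel--Delorme \cite{CD} and Bouaziz \cite{Bo}, and induction on Cartan subgroups is the classical route to it. Isolating a discrete parameter by an alternating sum of $\K$-types is also classical, and is done for $\GL_2$ in \cite[\S15]{BM}. Our use of the spectral side follows \cite{Mu,LM,FLM3,BM}. For $n=2$ and $F=\Q$, the logarithm of the level is visible in Huxley's formula for the scattering determinant \cite{Hux}.

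\section{Outline of the proof}
Part 2 deduces the counting theorems from Theorem \ref{ELM}. When $a$ is large, $q_a^{-s}$ is a sum of Paley--Wiener functions whose sizes decay faster than $e^{CR}$ grows. Theorem \ref{ELM} then applies to $q_a^{-s}$ itself, and can be summed over $\q$.

Part 3 proves Theorem \ref{ELM} with Arthur's trace formula. Since the archimedean integrals barely converge at $s=n$, we can afford to lose almost nothing in the spectral parameter. To construct test functions (\S\ref{sec:test}) we apply Arthur multipliers to a measure on the maximal compact subgroup. Multipliers must be symmetric under the complex Weyl group, which creates unwanted terms. We arrange that the orbital integrals of these terms live far from the identity, and remove them with a conjugation invariant cutoff.

On the geometric side (\S\ref{sec:geom}) we avoid weighted orbital integrals and count lattice points in a Siegel set. On the spectral side (\S\ref{sec:Eis}) the Fourier algebra norm controls the trace norms that occur. The second main term comes from the action of the local intertwining operators on newvectors.

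Throughout, $C$ and $c$ are large and small positive constants depending only on $n$ and $F$, and may change from line to line. So may the small number $\epsilon$. The integer $N$ is as large as needed, and $R\ge1$.

\part{Preliminaries}

\section{Archimedean structures}\label{sec:arch}

\subsection{Parameters}
Write $G=\GL_n$ and $G_\infty=G(F_\infty)$, and let $\K=\K_\infty\K_f$ be the standard maximal compact subgroup of $G(\A_F)$. The Cartan subgroups of $G_\infty$ are conjugate to the groups $T=\prod_vT_v$, where $T_v=(\C^\times)^n$ for complex $v$ and $T_v=(\C^\times)^{r_v}\times(\R^\times)^{n-2r_v}$ for real $v$. Put $r(T)=\sum_{v\text{ real}}r_v$.

A quasicharacter $\chi$ of $T$ has components $(z/|z|)^k|z|^{2\nu}$ on the factors $\C^\times$, and $\sgn(x)^\varepsilon|x|^\nu$ on the factors $\R^\times$. We write $\chi=(\delta,\nu)$, where $\delta$ collects the $k$'s and $\varepsilon$'s. At a real place, a component with $k\ge1$ determines a discrete series of $\GL_2(\R)$ of weight $k+1$. If all such $k$ are positive, normalized parabolic induction gives a standard module $I(\chi)$. Its character does not depend on the parabolic subgroup used.

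Let $V=\R^{nd}$, with one coordinate for each eigenvalue under each embedding $F\to\C$, and let $W=S_n^d$. Each factor $\C^\times$ of $T$ gives a \emph{pair} of coordinates, and each factor $\R^\times$ an unpaired one. Let $\fa\subset V$ consist of the vectors whose coordinates agree on every pair, and let $\fb=\fa^\perp$. We view $\nu$ in $\fa_\C$, and let $\kappa_\chi\in\fb$ have entries $(k/2,-k/2)$ on each pair. The infinitesimal character of $I(\chi)$ is $\lambda=\lambda_\chi=\kappa_\chi+\nu$. Put
\[
\la\chi\ra=1+\|\lambda\|,\qquad\beta(\chi)=\prod(1+|\lambda_i-\lambda_j|),
\]
the product running over the coordinates $i<j$ that belong to a common embedding.

Let $\h\subset\fa$ be the hyperplane on which the coordinates sum to zero, and let $D=\dim\h$. Let $\X$ be the set of the parameters of standard modules with $\nu\in\h_\C$, for all $T$, and let $\X_0$ be its subset with $\nu\in i\h$. Functions on $\X$ are always assumed invariant under permutations of like factors of each $T_v$. For $\pi\in\FF$ we have $\pi_\infty=I(\chi)$ with $\chi=(\delta_\pi,\nu_\pi)\in\X$. The entries of $\Re\nu_\pi$ lie in $(-\frac12,\frac12)$, and $\chi$ is Hermitian: a permutation fixing $\delta_\pi$ takes $\nu_\pi$ to $-\overline{\nu_\pi}$. We write $h(\pi_\infty)=h(\chi)$, and
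\[
\|h\|_k=\sum_\delta\int_{i\h}|h(\chi)|\,\beta(\chi)\la\chi\ra^k\,d\nu .
\]
By the explicit formulae in \cite[\S6.4]{BM}, the Plancherel density on $\X_0$ is $\ll\beta$, and is $\gg\beta\prod\min(1,|\nu_i-\nu_j|)^2$, the product being over distinct factors of each $T_v$. By \cite[Lemma 6.5]{BM}, the $\beta$-volume of the set $X\le q(\chi)\le2X$ is $O(X^{n-1/d})$. As $\la\chi\ra\ll q(\chi)$ on $\X_0$, this gives
\begin{equation}\label{conv}
\|q^{-\sigma}\|_\epsilon<\infty\qquad(\sigma\ge n-\tfrac1{2d}).
\end{equation}

A function $m\ge0$ on $\X_0$ is \emph{moderate} if $m(\delta,\nu)\ll(1+\|\nu-\nu'\|)^Cm(\delta,\nu')$. We extend such functions to $\X$ by $m(\delta,\nu)=m(\delta,i\Im\nu)$.

\subsection{Paley--Wiener functions}
Let $\PW_R$ consist of the functions $h$ on $\X$ such that $\|h\|_k<\infty$ for all $k$, and such that each $h(\delta,\cdot)$ is the Fourier--Laplace transform of a smooth function on $\h$ supported in the ball of radius $R$. Any such transform $\Phi$, with values in a Banach space, is reproduced by convolution with a kernel of type $2R$. Hence
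\begin{equation}\label{PP}
\|\Phi(x+iy)\|\ll R^De^{2R\|x\|}\int_\h\|\Phi(iy')\|(1+R\|y-y'\|)^{-N}dy'.
\end{equation}
It follows that, if $c$ is small, the set where some $|\nu_i-\nu_j|$ is less than $c/R$ carries at most half of $\|h\|_k$. Therefore
\begin{equation}\label{betapl}
\|h\|_k\ll_kR^C\int|h(\chi)|\la\chi\ra^k\pl\qquad(h\in\PW_R).
\end{equation}

\subsection{The Fourier algebra}\label{sec:FA}
Let $\mathcal H_R$ be the space of smooth functions on $G^1_\infty$ supported in the ball $\K_\infty\exp(B(0,R))\K_\infty$. For $f\in\mathcal H_R$, the function $\widehat f(\chi)=\tr I(\chi)(f)$ lies in $\PW_{CR}$. Writing $\|\cdot\|_{\tr}$ for the trace norm, put
\[
\|f\|_A=\int\|\pi(f)\|_{\tr}\pl(\pi),\qquad\|f\|_{A,k}=\sum_{\deg X\le k}\|X*f\|_A,
\]
where $X$ runs over the monomials in a basis of the Lie algebra. Then $\|f\|_A$ is the least value of $\|\xi\|\|\xi'\|$ over all ways of writing $f$ as a matrix coefficient $\la L(g)\xi,\xi'\ra$ of the regular representation \cite{Ey}. It is submultiplicative, dominates $\|f\|_\infty$, and does not increase under restriction to a direct factor. By the Leibniz rule and Sobolev's inequality, multiplication by a smooth function with derivatives $O(e^{O(R)})$ increases $\|\cdot\|_{A,k}$ on $\mathcal H_R$ by a factor $O(e^{C_kR})$.

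Let $\mathcal D=1-\sum X_i^2$, for an orthonormal basis adapted to the Cartan decomposition. This is a combination of the Casimir elements of $G^1_\infty$ and $\K_\infty$. In a unitary subquotient of $I(\chi)$ with $\Re\nu$ bounded, it therefore acts on the $\K_\infty$-type $\tau$ by a scalar
\begin{equation}\label{Delta}
\asymp\la\chi\ra^2+\|\tau\|^2 .
\end{equation}
With \eqref{betapl}, this gives
\begin{equation}\label{garbage}
\|\widehat f\|_k\ll_kR^C\|f\|_{A,k}\qquad(f\in\mathcal H_R,\ k\text{ even}).
\end{equation}

\part{Proof of the counting theorems}

\section{Bounding the cuspidal spectrum}
The lemmas of this section use Theorem \ref{ELM}(1) only for the groups indicated. This will allow us to apply them inductively in Part 3.

\begin{lemma}\label{local}
Assume Theorem \ref{ELM}(1) for $\GL_n$. For $\chi=(\delta,\nu)\in\X_0$,
\[
\sum_{\substack{\q_\pi=\q,\ \delta_\pi=\delta\\ \|i\Im\nu_\pi-\nu\|\le1/R}}e^{R\|\Re\nu_\pi\|}\ll\big(\N\q^n+e^{CR}\N\q^{n-1/2}\big)R^{-D}\beta(\chi)\la\chi\ra^\epsilon .
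\]
\end{lemma}

\begin{proof}
We use the purely archimedean \cite[Lemma 9.3]{BM}. It provides $H\in\PW_R$, supported on the orbit of $\delta$, which is nonnegative at Hermitian parameters and is $\gg e^{cR\|\Re\nu'\|}$ at the unitary parameters $(\delta,\nu')$ with $\|i\Im\nu'-\nu\|\le1/R$. On $i\h$ it is bounded by $O(1)$ functions $(1+R\|\cdot-\nu''\|)^{-N}$, with $\nu''$ within $O(1)$ of the orbit of $\nu$. Thus $\|H\|_\epsilon\ll R^{-D}\beta(\chi)\la\chi\ra^\epsilon$. Apply Theorem \ref{ELM}(1) to $H$, with $R/c$ in place of $R$, and cover the ball of radius $1/R$ by $O(1)$ balls of radius $c/R$.
\end{proof}

For a Levi subgroup $M=\prod\GL_{n_i}$, let $\fa_M^*$ be the space of real twists $\prod|\det_i|^{s_i}$ with $\sum n_is_i=0$. For $\sigma=\otimes\sigma_i$ with $\sigma_i\in\FF_{n_i}$, and $\lambda\in i\fa_M^*$, the representation of $G_\infty$ induced from the twist $\sigma_\lambda$ is a standard module. We write $m(\sigma_\lambda)$ for the value of $m$ at its parameter.

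\begin{lemma}\label{levi}
Assume Theorem \ref{ELM}(1) for each $\GL_{n_i}$. If $m$ is moderate, then
\[
\sum_{\sigma:\ \q_{\sigma_i}=\q_i}\int_{i\fa_M^*}m(\sigma_\lambda)\,d\lambda\ll\|m\|_\epsilon\prod_i\N\q_i^{n_i}.
\]
\end{lemma}

\begin{proof}
The space $\h$ is the orthogonal sum of $\fa_M^*$ and of the corresponding spaces for the $\GL_{n_i}$. Cover the latter by unit balls and apply Lemma \ref{local} with $R=1$. The product of the functions $\beta$ of the factors is at most $\beta$.
\end{proof}

\section{Holomorphic test functions and the zeta function}

\begin{prop}\label{holo}
Let $\eta>0$, and let $m$ be moderate with $\|m\|_\epsilon<\infty$. Let $h$ be holomorphic on the tube $\|\Re\nu\|\le\eta$, and also defined at all $\pi_\infty$ with $\pi\in\FF$. Suppose that $|h|\le m$ at all these points.
\begin{enumerate}
\item There is $\theta=\theta(\eta)>0$ such that $\mathcal N(\q,h)=v_n\mathfrak M(\q)\int h\pl+O(\N\q^{n-\theta}\|m\|_\epsilon)$.
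\item If $\eta\ge\eta_0(n,F)$, both parts of Theorem \ref{ELM} hold for $h$, with $\|m\|_\epsilon$ in place of $e^{CR}\|h\|_\epsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $h$ is rapidly decreasing. Indeed, we can multiply it by $\exp(t\la\nu,\nu\ra-t\|\kappa_\chi\|^2)$ and let $t\to0^+$, Lemma \ref{levi} giving dominated convergence.

Cut the inverse Fourier transform of each $h(\delta,\cdot)$ by a smooth radial partition of unity into pieces supported in the shells $j-1\le\|H\|\le j+1$. This gives $h=\sum_{j\ge1}h_j$ on $\|\Re\nu\|<\eta$, with $h_j\in\PW_{j+1}$. Divide each shell into $O(j^D)$ pieces of unit size, and for each piece shift the contour by $\eta$ in its direction. We find
\[
|h_j(\chi)|\ll_\eta j^De^{(j+1)\|\Re\nu\|-\eta j}\,m(\chi).
\]
If $\eta$ exceeds both $C+1$ and $\sqrt{nd}$, we may sum Theorem \ref{ELM} over $j$. This proves (2).

For (1), let $J=1+\lfloor c\log\N\q\rfloor$ and $h'=\sum_{j\le J}h_j$. At tempered and at cuspidal parameters we have
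\[
|h-h'|\ll J^Ce^{-\eta J/2}e^{2J\|\Re\nu\|}\,m .
\]
When $\|\Re\nu\|\le\eta/2$ this follows by summing over $j>J$. Otherwise it follows by bounding $h$ and $h'$ separately. By Lemma \ref{local} with $R=2J$, replacing $h$ by $h'$ changes both sides of (1) by $O(J^Ce^{-\eta J/2}\N\q^n\|m\|_\epsilon)$. For $h'$, the error in Theorem \ref{ELM}(1) is $O(\N\q^{n-1/2}\|m\|_\epsilon)$ if $c$ is small.
\end{proof}

Write $\mu_{vj}=\delta_{vj}+\nu_{vj}$, where $\delta_{vj}\ge0$ depends only on $\delta$ and $\nu_{vj}$ is an entry of $\nu$. At Hermitian parameters,
\[
\log q_a(\chi)=\sum_{v,j}\frac{d_v}2\big(\log(a+\delta_{vj}+\nu_{vj})+\log(a+\delta_{vj}-\nu_{vj})\big).
\]
We use this formula to extend $q_a$ holomorphically. For $\|\Re\nu\|\le a/2$, the gradient of $\log q_a$ is at most $C/a$. Hence $|\arg q_a|\le\alpha/4$ on the tube of width $\eta=ca\alpha$. For $n-\frac1{2d}\le\Re s\le n+2$, Proposition \ref{holo} therefore applies to
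\begin{equation}\label{hs}
h_s=q_a^{-s},\qquad m\asymp e^{\alpha|\Im s|/4}q^{-\Re s},
\end{equation}
and $\|m\|_\epsilon\ll e^{\alpha|\Im s|/4}$ by \eqref{conv}. We choose $A$ so that $cA\ge\eta_0$ for each of $\GL_1,\dots,\GL_n$.

\begin{proof}[Proof of Theorem \ref{zeta}, except for the last assertion]
Summing Proposition \ref{holo}(1) against $\N\q^{-s}$ gives
\begin{equation}\label{Z}
Z(s)=v_n\frac{\zeta_F(s-n)}{\zeta_F(s)^{n+1}}\int q_a^{-s}\pl+O(e^{\alpha|\Im s|/4}),
\end{equation}
with a holomorphic remainder, for $\Re s\ge n+1-\theta/2$. If $a\alpha\ge A$, Proposition \ref{holo}(2) gives the same for $\Re s\ge n+\epsilon$. The weighted count follows by Mellin inversion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The sum to be evaluated is
\[
\sum_\q\frac1{2\pi i}\int_{(n+2)}\widetilde w(s)\Big(\frac Q{\N\q}\Big)^s\mathcal N(\q,h_s)\,ds .
\]
Insert Theorem \ref{ELM}(2), in the form given by Proposition \ref{holo}(2), and write $\log\N\q=\log Q+\log(\N\q/Q)$. By Lemma \ref{levi},
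\[
\mathcal E(\q,h_s)\ll e^{\alpha|\Im s|/4}\sum_{\q_1\q_2=\q}\N\q_1\N\q_2^{n-1},
\]
and the last sum satisfies \eqref{negl}. Enlarging $\varrho$, we obtain
\[
\mathcal N(\q,h_s)=v_n\mathfrak M(\q)\int h_s\pl-c_n\mathcal E(\q,h_s)\log Q+O\Big(e^{\alpha|\Im s|/4}\varrho(\q)\big(1+|\log(\N\q/Q)|\big)\Big).
\]
The remainder is holomorphic in $s$. For $\N\q\le Q$ we move its contour to $\Re s=n-\frac1{2d}$, and for $\N\q>Q$ we leave it in place. Dyadic summation and \eqref{negl} bound its total contribution by $Q^n(\log Q)^{b-1}$.

The first term sums to the main term of \eqref{Z}. Moving the contour to $\Re s=n$, we get $\widetilde w(n+1)\mathscr AQ^{n+1}+O(Q^n)$.

Since $q_a$ is multiplicative under induction, the second term leads to
\begin{equation}\label{ZM}
\sum_\q\frac{\mathcal E(\q,h_s)}{\N\q^s}=\frac1{2\pi}\int_\R Z_1\big(s,\tfrac{n-1}nt\big)Z_{n-1}\big(s,-\tfrac tn\big)\,dt .
\end{equation}
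On $\GL_m$, put $\rho_m(t)=\|q(\,\cdot\otimes|\det|^{it})^{-m-1/2}\|_\epsilon$. We have $q\asymp\prod(1+|\lambda_i|)$ and $\beta\le\prod(1+|\lambda_i|)^{m-1}$, the products being over all coordinates. Hence $\rho_m$ is integrable. It is also bounded, since $\rho_m(t)\asymp\rho_m(t')$ for $|t-t'|\le1$.

The proof of \eqref{Z} applies to $Z_m(s,t)$ for $m+\frac12\le\Re s\le n+2$, with a remainder $O(\rho_m(t)e^{\alpha|\Im s|/4})$. The residue at $s=m+1$ is $\mathscr R_m(t)$. So \eqref{ZM} continues to $\Re s\ge n-\frac12$, where it grows at most like $|s|^Ce^{\alpha|\Im s|/2}$. Its only pole is at $s=n$, of order $b$ and with leading coefficient $\mathscr B/c_n$. Shifting the contour to $\Re s=n-\frac12$ completes the proof.
\end{proof}

The last assertions of Theorems \ref{zeta} and \ref{sharp} follow from Theorem \ref{main} with $w(x)=e^{-x}$ and $\alpha=1$. Indeed, if $S(Q)$ denotes the weighted count, then
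\[
\Gamma(s)Z(s)=\int_0^\infty S(Q)Q^{-s}\frac{dQ}Q,\qquad S(Q)=\int_0^\infty|\{\pi:Q_a(\pi)\le Qx\}|\,e^{-x}dx .
\]

\section{From smooth to sharp}
We now prove the first assertion of Theorem \ref{sharp}, for large $Q$. By \cite[Corollary 6.2]{BM},
\[
v_n\sum_\q\mathfrak M(\q)\,\widehat\mu^{\rm pl}\{q\le Q/\N\q\}=\mathscr C(\FF)Q^{n+1}+O(Q^{n+1-c}).
\]
By Lemma \ref{levi} with $M=G$ and \eqref{conv}, each ideal $\q$ contributes $O(Q^n)$ to this sum and to the count. We may therefore assume that $Q^{1/2}<\N\q\le Q$.

Put $X=Q/\N\q$ and $R=c\log Q$, and let $g$ be the indicator function of $\{\chi\in\X:q(\chi)\le X\}$. Fix a radial Paley--Wiener function $\phi$ of type $1$ with integral $1$ over $i\h$, and set
\[
h(\delta,\nu)=R^D\int_{i\h}g(\delta,\nu')\phi(R(\nu-\nu'))\,d\nu'.
\]
Then $h\in\PW_R$ and $\|h\|_\epsilon\ll X^n$. If $c$ is small, the errors in Theorem \ref{ELM}(1) add up to $O(Q^{n+1/2})$.

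It remains to compare $h$ with $g$. Let $\nu=x+iy$ and $u=\log(q(\delta,iy)/X)$. If $g(\delta,\nu)\ne g(\delta,iy')$, then $|u|\le C\log(1+\|x\|+\|y-y'\|)$. The kernel has integral $1$ for complex $\nu$ as well, so
\[
|h-g|(\delta,\nu)\ll e^{2R\|x\|}\big(1+R(e^{|u|/C}-1)\big)^{-N}\ll e^{2R\|x\|}\Psi(u),
\]
where $\Psi(u)=e^{-(n+2)|u|}(1+R|u|)^{-2}$. The value $\Psi(u)$ changes by a bounded factor when $y$ moves by $1/R$. By Lemma \ref{local} with $2R$ in place of $R$, passing from $h$ to $g$ therefore costs $O(\N\q^n\|\Psi(\log(q/X))\|_\epsilon)$.

By Landau's ideal theorem, for $Y\gg Q^{1/2}$ there are $O(Y/R)$ ideals with norm in $[Y,Ye^{1/R}]$. So for each $\chi\in\X_0$,
\[
\sum_{\N\q>Q^{1/2}}\N\q^n\,\Psi\Big(\log\frac{\N\q\,q(\chi)}Q\Big)\ll\frac1R\Big(\frac Q{q(\chi)}\Big)^{n+1}.
\]
Integrating over $\chi$ and using \eqref{conv}, we find that the total cost is $O(Q^{n+1}/\log Q)$.\qed

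\part{Proof of Theorems \ref{ELM} and \ref{PW}}

\section{Construction of test functions}\label{sec:test}

In this section we prove Theorem \ref{PW}. The definitions of \S\ref{sec:arch} make sense for $G_\infty=G_\infty^1\times\R_{>0}$, with $\fa$ in place of $\h$, and it suffices to prove the theorem for this group. Indeed, we can multiply $h$ by a fixed Paley--Wiener function of the extra variable, and restrict the resulting $f$ to $G_\infty^1$.

\subsection{Reduction to one Cartan subgroup}
Let $W_T\subset W$ be the stabilizer of the set of pairs. It is generated by the permutations of like factors of the $T_v$ and by the group $W_c$ of complex conjugations of the factors $\C^\times$ at real places. Let $\sgn(u)=\pm1$ be the parity of the number of conjugations in $u\in W_T$. We extend functions on $\X$ to all quasicharacters of $T$ by the rule $h(u\chi)=\sgn(u)h(\chi)$. Put
\[
F_f^T(x)=|D^G(x)|^{1/2}\prod\sgn(\Im z)\int_{T\backslash G_\infty}f(g^{-1}xg)\,dg,
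\]
where $D^G$ is the Weyl discriminant and $z$ runs over the $\C^\times$-components of $x\in T$ at real places. By the formulae for induced characters and for the discrete series of $\GL_2(\R)$, the trace $\widehat f(\chi)$ is a nonzero constant times $\int_TF_f^T\chi$, plus integrals of the $F_f^{T'}$ with $r(T')<r(T)$.

Say that $f$ \emph{starts at $T$} if $\widehat f$ vanishes on the quasicharacters of every $T'\ne T$ with $r(T')\le r(T)$. By induction on $r(T')$, this holds if and only if $F_f^{T'}=0$ for these $T'$. In that case the restriction of $\widehat f$ to the quasicharacters of $T$ is the Fourier transform of $F_f^T$, up to the constant. If $\psi$ is a smooth class function, then $\psi f$ also starts at $T$, and $F^T_{\psi f}=\psi F_f^T$.

\begin{prop}\label{oneT}
Let $h\in\PW_R$ be supported on the orbit of a single discrete parameter $\delta$ of $T$. There is $f\in\mathcal H_{CR}$, starting at $T$, such that $\widehat f=h$ on the quasicharacters of $T$ and $\|f\|_{A,k}\ll e^{C_kR}\|h\|_k$ for all $k$.
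\end{prop}

This implies Theorem \ref{PW}. Suppose that $h$ vanishes whenever $r(T)<r$. Apply the proposition to every $\delta$ with $r(T)=r$, and add up the results. The sum $f$ converges in $\mathcal H_{CR}$. The difference $h-\widehat f\in\PW_{CR}$ vanishes whenever $r(T)\le r$, and $\|h-\widehat f\|_k\ll e^{C_kR}\|h\|_k$ for even $k$ by \eqref{garbage}. After at most $nd$ such steps nothing is left.

For the rest of the section we fix $T$ and $\delta$, with the integers $k_j$ in nonincreasing order at each place, and positive at real places. Let $\kappa\in\fb$ be the corresponding vector, and let $\mathcal C$ be the convex hull of $W\kappa$. We call a $\K_\infty$-type \emph{close} if, at every place, its highest weight is within $O(1)$ of $(k_1,k_2,\dots)$, padded with zeros.

\subsection{A measure on the maximal compact subgroup}
\begin{lemma}\label{seed}
There is a class function $E$ on $\K_\infty$, viewed as a measure on $G_\infty$, with the following properties.
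\begin{enumerate}
\item $E$ starts at $T$. For a quasicharacter $\chi$ of $T$, we have $\widehat E(\chi)=e\sgn(u)$ if all the parities $\varepsilon$ of $\chi$ vanish and $\kappa_\chi=u\kappa$ with $u\in W_T$. Otherwise $\widehat E(\chi)=0$. Here $e\ge1$ is a constant.
\item $E=\sum a_\tau\overline{\operatorname{ch}\tau}$, with $O(1)$ terms, $a_\tau\ll1$, and every $\tau$ close.
\end{enumerate}
Moreover, if a close type occurs in any $I(\chi')$, then $\kappa_{\chi'}$ is within $O(1)$ of $\mathcal C$, and the multiplicity is $\ll(1+\min_{u\in W}\|u\kappa_{\chi'}-\kappa\|)^C$.
\end{lemma}

\begin{proof}
We work at one place at a time. By Frobenius reciprocity, $\widehat E(\chi')$ is the pairing of the restriction of $E$ with the inducing representation, taken over the maximal compact subgroup of the inducing Levi.

At a complex place let $E=\sum_{u\in S_n}\prod_jz_{u(j)}^{-k_j}$, where the $z_j$ are the eigenvalues. Then (1) is clear.

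At a real place put $e_k(\theta)=2\cos(k+1)\theta-2\cos(k-1)\theta$, which vanishes at $0$ and $\pi$. Regard it as a virtual character of $\mathrm O(2)$, vanishing on reflections. Its pairing with the discrete series of weight $k'+1$ is $1$ if $k'=k$ and $0$ otherwise. For an element of $\mathrm O(n)$ with nonreal eigenvalues $e^{\pm i\theta_1},\dots,e^{\pm i\theta_p}$, let
\[
E=\sum_{j_1,\dots,j_r\text{ distinct}}e_{k_1}(\theta_{j_1})\cdots e_{k_r}(\theta_{j_r}),\qquad r=r_v.
\]
This vanishes on $\mathrm O(2)^{r'}\times\mathrm O(1)^{n-2r'}$ if $r'<r$. If $r'=r$, it restricts to the symmetrization of $e_{k_1}\otimes\dots\otimes e_{k_r}\otimes1$. This proves (1).

On each component of the compact group, $E$ is a trigonometric polynomial in the angles with $O(1)$ terms. Its frequencies are within $O(1)$ of the Weyl orbit of $(k_1,k_2,\dots)$. So (2) follows from Weyl's integration and character formulae, which for both components of $\mathrm O(n)$ are in \cite[Ch.~VII]{We}.

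Finally, let $\tau$ be close, with highest weight $\Lambda$, and order the $k'_j$ of $\chi'$ like the $k_j$. At a complex place, $[I(\chi'):\tau]$ is the multiplicity of the weight $k'$ in $\tau$. At a real place it is $\ll$ the sum of the multiplicities of the weights $m$ with $m_j>k_j'$ for $j\le r'$. The weights of $\tau$ lie in the convex hull of the Weyl orbit of $\Lambda$, which gives the claim on $\kappa_{\chi'}$. Since $\sum|m_j|\le\sum|\Lambda_j|$, the weights just described are within $O(1+\|k'-k\|)$ of $\Lambda$. Their number is thus polynomial in $\|k'-k\|$, and so are their multiplicities, which are bounded by Kostant's partition function.
\end{proof}

\subsection{Multipliers}
We recall Arthur's multiplier theorem \cite[Theorem III.4.2]{A2}, \cite[I, Proposition 3.1]{A1}. Let $\Phi$ be the Fourier--Laplace transform of a $W$-invariant distribution on $V$ supported in the ball of radius $R'$, and let $f\in\mathcal H_R$ be $\K_\infty$-finite. Then there is a $\K_\infty$-finite $\Phi*f\in\mathcal H_{C(R+R')}$ with $I(\chi)(\Phi*f)=\Phi(\lambda_\chi)I(\chi)(f)$ for all $\chi$.

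Let $B\in\fb$ have the entries $(n+1-j,-(n+1-j))$ on the $j$-th pair at each place. For $u\in W$, we have $u^{-1}B\in\fb$ if and only if $u\in W_T$. We claim that
\begin{equation}\label{dom}
\la y-\kappa,B\ra\le-c\|y-\kappa\|\qquad(y\in\mathcal C).
\end{equation}
Indeed, in each embedding we can order the coordinates so that $\kappa$ and $B$ are both nonincreasing, and $B$ drops by at least $1$ wherever $\kappa$ drops. The sums $S_j=\sum_{i\le j}(\kappa_i-y_i)$ are nonnegative. By partial summation, $\la\kappa-y,B\ra$ is at least the sum of the $S_j$ with $\kappa_j>\kappa_{j+1}$. If $\kappa$ is constant on a maximal block $j_0<i\le j_1$, then $-S_{j_1}\le y_i-\kappa_i\le S_{j_0}$ there. This proves the claim.

We need some further data. Fix the transform $p_0$ of a smooth compactly supported function on $\fb$ with $p_0(0)=1$, and put
\[
p(y)=p_0(y)\prod_{\kappa'\in W_T\kappa,\ \kappa'\ne\kappa}\frac{e^{\la y,B\ra}-e^{\la\kappa'-\kappa,B\ra}}{1-e^{\la\kappa'-\kappa,B\ra}}\qquad(y\in\fb_\C).
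\]
By \eqref{dom}, the denominators are $\gg1$. So $p$ is a Paley--Wiener function of bounded type, uniformly in $\kappa$. It equals $1$ at $0$ and vanishes at the other points $\kappa'-\kappa$.

Let $\gamma\in\fa$ have the parities $\varepsilon$ of $\delta$ as its unpaired coordinates, and zeros elsewhere. Let $X(g)=\prod_{v\text{ real}}\tr\wedge^{l_v}g_v$, where $l_v$ is the number of odd parities at $v$. On $T$ we have $X(x)=\sum_{\gamma'\in W\gamma}x^{\gamma'}$, where $x^{\gamma'}$ is the algebraic character with parameter $\gamma'$. An element $\gamma'\in W\gamma$ whose projection to $\fa$ is $\gamma$ must equal $\gamma$. So there is a fixed, finitely supported signed measure $\zeta$ on the unit ball of $\fa$ such that
\begin{equation}\label{zetameas}
\int e^{\la\gamma'-\gamma,Z'\ra}d\zeta(Z')=\mathbf 1_{\gamma'=\gamma}\qquad(\gamma'\in W\gamma).
\end{equation}

Finally, fix $B'\in\fa$ with distinct entries on distinct factors of $T$. Choose $t_1,t_2,t_3$ so that each of $t_1/R$, $t_2/t_1$, $t_3/t_2$ is a sufficiently large constant. For $Z=t_1B'+Z'$, with $Z'$ in the support of $\zeta$, define functions on $V_\C$ by
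\[
g_Z(\lambda)=h(\delta,\lambda_\fa-\gamma)\,p(\lambda_\fb-\kappa)\,e^{\la\lambda-\kappa-\gamma,\,t_2B+Z\ra},\qquad\varphi_Z(\lambda)=e^{\la\lambda-\kappa,\,t_3B-Z\ra}.
\]
Let $G_Z$ and $\Phi_Z$ be the sums of their translates under $W$, and put
\[
f_0=\int\Phi_Z*\big(X\cdot(G_Z*E)\big)\,d\zeta(Z').
\]

\begin{lemma}\label{f0}
The function $f_0$ is well defined, lies in $\mathcal H_{CR}$ and starts at $T$. It satisfies $\|f_0\|_{A,k}\ll e^{C_kR}\|h\|_k$.
\end{lemma}

\begin{proof}
Suppose that $\Re\lambda$ is within $O(1)$ of $\mathcal C$. By \eqref{dom}, the factor $e^{\la\lambda-\kappa,t_2B\ra}$ decays in $\|\Re\lambda-\kappa\|$ faster than the other factors of $g_Z$ grow. The same holds for $t_3B$ in $\varphi_Z$. With \eqref{PP}, we get
\[
|g_Z(\lambda)|\ll e^{CR}\int_\fa|h(\delta,iy)|\,(1+\|\lambda-\kappa-iy\|)^{-N}dy,\qquad|\varphi_Z(\lambda)|\ll e^{CR}.
\]
By Lemma \ref{seed}, these bounds apply to every $u\lambda_{\chi'}$ for which $I(\chi')$ is tempered and contains a close type. Also $\|I(\chi')(E)\|_{\tr}\le\sum|a_\tau|\,[I(\chi'):\tau]$, which is polynomial in the distance from $W\kappa_{\chi'}$ to $\kappa$. At $u\lambda_{\chi'}$, the weights $\beta$ and $\la\cdot\ra^k$ exceed their values at $\kappa+iy$ by at most a power of $1+\|u\lambda_{\chi'}-\kappa-iy\|$. Integrating over $\chi'$ gives
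\[
\int|G_Z(\lambda_{\chi'})|\,\|I(\chi')(E)\|_{\tr}\,(\la\chi'\ra+\|\kappa\|)^k\pl(\chi')\ll e^{CR}\|h\|_k .
\]

Convolve $E$ with an approximate identity that is invariant under conjugation by $\K_\infty$, and apply the multiplier theorem. By \eqref{Delta} and dominated convergence, the resulting functions converge in every $\|\cdot\|_{A,k}$. Their limit defines $G_Z*E\in\mathcal H_{CR}$, and $\|G_Z*E\|_{A,k}\ll e^{CR}\|h\|_k$.

Multiplication by $X$ costs a factor $e^{C_kR}$. It also keeps the $\K_\infty$-types close, because $X$ is the character of a fixed finite-dimensional representation. So $\Phi_Z$ is $O(e^{CR})$ wherever it matters. Each step preserves the property of starting at $T$.
\end{proof}

\subsection{Proof of Proposition \ref{oneT}}
For a quasicharacter $\chi$ of $T$ with $\lambda=\lambda_\chi$, we have
\[
\widehat f_0(\chi)=\sum_{u,u'\in W}\ \sum_{\gamma'\in W\gamma}\widehat E(\chi x^{\gamma'})\int\varphi_Z(u'\lambda)\,g_Z(u\lambda+u\gamma')\,d\zeta(Z').
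\]
Only finitely many discrete parameters of $\chi$ occur. Identify $\fa$ with the split part of $T$, by taking logarithms of the absolute values of the eigenvalues. As a function of $\nu$, each term is then the transform of a function on $\fa$ supported within $O(R)$ of the projection of
\[
t_3\,u'^{-1}B+t_2\,u^{-1}B+t_1(u^{-1}B'-u'^{-1}B').
\]
Call the term \emph{near} if $u\in W_T$ and $u'\in W_cu$, and \emph{far} otherwise. For a far term, at least one of the three vectors has nonzero projection, and the first such vector dominates. So far terms are supported at distance $\ge ct_1$ from the origin.

The near terms add up to $\sum_{u\in W_T}\sgn(u)U(u\chi)$, where
\[
U(\chi)=\sum_{u'\in W_c}\sum_{\gamma'}\widehat E(\chi x^{\gamma'})\int\varphi_Z(u'\lambda)\,g_Z(\lambda+\gamma')\,d\zeta(Z').
\]
As $W_c$ fixes $\fa$, the integrand depends on $Z$ only through $e^{\la\gamma'-\gamma,Z\ra}$. By \eqref{zetameas}, only $\gamma'=\gamma$ survives. Lemma \ref{seed}(1) then forces the parities of $\chi$ to be those of $\delta$, and $\kappa_\chi$ to lie in $W_T\kappa$. The factor $p$ forces $\kappa_\chi=\kappa$. So $U$ is supported on the discrete parameter $\delta$, and
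\[
U(\delta,\nu)=e\,h(\delta,\nu)\sum_{u'\in W_c}e^{t_3\la u'\kappa-\kappa,B\ra}.
\]
The near terms thus add up to $e'h$, for a constant $e'\ge1$.

Let $P(g)$ be the sum of the squared absolute values of the coefficients of the characteristic polynomials of the $g_v^{\pm1}$. Let $\psi(g)=\psi_0(e^{-CR}P(g))$, for a fixed smooth cutoff $\psi_0$. We can arrange that $\psi=1$ on the elements of $T$ whose split part has norm at most $R$, and that $\psi=0$ on those whose split part has norm at least $C_0R$, with $C_0$ independent of the $t_i$. If $t_1/R$ is large enough, multiplication by $\psi$ removes the far terms from $F^T_{f_0}$ and does not change the sum of the near ones. By Lemma \ref{f0}, the function $f=\psi f_0/e'$ has all the required properties.\qed

\section{Bounding the geometric contributions}\label{sec:geom}

From now on, $f\in\mathcal H_R$ is a function on $G^1_\infty$, invariant under conjugation by $\K_\infty$. We fix a large even $k=k(n,F)$ and put
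\[
\|f\|_*=\|f\|_A^{1-\epsilon}\|f\|_{A,k}^\epsilon .
\]
For $n\ge2$, a quantity depending on $f$ and $\q$ is \emph{negligible} if it is $\ll e^{CR}\varrho(\q)\|f\|_*$, for a fixed $\varrho$ satisfying \eqref{negl}. Dirichlet convolution with a function of size $O(\N\ee^{1/2})$ preserves negligibility.

Let $J$ be Arthur's distribution. For a function $\phi$ on $\K_f$, put
\[
J^\flat(\phi)=J(f\otimes\phi)-v_nf(1)\phi(1).
\]
Let $\varepsilon_\q$ be the idempotent of the Hecke subgroup $K_1(\q)$, whose index is $\varphi_n(\q)$. Let $d_n$ be the $n$-fold divisor function. Recall that an irreducible generic $\pi_f$ has $d_n(\q/\q_\pi)$ independent $K_1(\q)$-fixed vectors \cite{Re}, and that $\varphi_n=d_n\star\mathfrak M$. Put $\mathcal E^+(\q)=(d_n\star\mathcal E(\cdot,\widehat f))(\q)$.

\begin{prop}\label{geom}
We have $J^\flat(\varepsilon_\q)\ll e^{CR}\N\q^{n-1+\epsilon}\|f\|_*$. If $n\ge3$, then $J^\flat(\varepsilon_\q)$ is negligible. If $n=2$, then $J^\flat(\varepsilon_\q)+\frac14\mathcal E^+(\q)\log\N\q$ is negligible.
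\end{prop}

\subsection{Reduction to counting}
Every element $x$ of a fixed Siegel set lies in $t\Omega$. Here $\Omega$ is compact and $t=\operatorname{diag}(t_1,\dots,t_n)$ is a positive real matrix with $t_i/t_{i+1}\gg1$. Put $\delta_0(t)=\prod_{i<j}(t_i/t_j)^d$. Let $\Gamma(x)$ be the set of $\gamma\ne1$ in $G(F)$ with $x^{-1}\gamma x\in\operatorname{supp}f\times\K_f$. We say that $\phi$ has \emph{density at most $\Theta$} if, for all such $x$,
\[
\sum_{\gamma\in\Gamma(x)}|\phi(x_f^{-1}\gamma x_f)|\ll e^{CR}\,\Theta\,\delta_0(t).
\]

\begin{lemma}\label{trunc}
Suppose that $\phi$ factors through $\GL_n(\mathcal O_F/\nn)$, is bounded by $\N\nn^n$, and has density at most $\Theta$. Then
\[
J^\flat(\phi)\ll e^{CR}\N\nn^\epsilon(\Theta+\N\nn^{-n})\|f\|_* .
\]
The same holds for the part of $J^\flat$ attached to any set of characteristic polynomials, the density being computed over the corresponding $\gamma$.
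\end{lemma}

\begin{proof}
We have $J=\sum_{\mathfrak o}J_{\mathfrak o}$, the sum being over characteristic polynomials, and $J_{\mathfrak o}$ is the value at $T=0$ of a polynomial $J^T_{\mathfrak o}$ of degree less than $n$. Let $d(T)$ be the least value of a simple root at $T$. Finis and Lapid \cite[\S\S1, 5]{FL} prove that, for $d(T)$ larger than a constant,
\begin{equation}\label{FL}
\sum_{\mathfrak o}\Big|J_{\mathfrak o}^T(\Phi)-\int_{G(F)\backslash G(\A_F)^1_{\le T}}\sum_{\gamma\in\mathfrak o}\Phi(x^{-1}\gamma x)\,dx\Big|\le\mu(\Phi)(1+\|T\|)^Ce^{-d(T)},
\end{equation}
where $\mu$ is an $L^1$-Sobolev seminorm that depends polynomially on the level. For $\Phi=f\otimes\phi$ we thus have $\mu(\Phi)\ll e^{CR}\N\nn^C\|f\|_{A,k}$.

The term $\gamma=1$ of the truncated integral is $\Phi(1)(v_n+O(e^{-d(T)/2}))$. The measure on the Siegel set is $\delta_0(t)^{-1}d^\times t$, and the truncation confines $\log t$ to a ball of radius $O(1+\|T\|)$. So the other terms contribute $O(e^{CR}\Theta(1+\|T\|)^{n-1}\|f\|_\infty)$.

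Choose $T_1$ on a fixed ray, with $d(T_1)$ a large multiple of $R+\log\N\nn+\log(\|f\|_{A,k}/\|f\|_A)$. Recover the value at $T=0$ by Lagrange interpolation from $T_1,2T_1,\dots,nT_1$. This proves the lemma.
\end{proof}

For $y\in\K_f$, let $\ee_1\mid\ee_2\mid\dots\mid\ee_n$ be the elementary divisors of $y-1$. They are ideals of $\widehat{\mathcal O}_F$, possibly zero.

\begin{lemma}\label{count}
\begin{enumerate}
\item The indicator function of $\dd\mid\ee_1$ has density at most $\N\dd^{1-n}$. If $n=1$, its density is zero unless $\N\dd\le e^{CR}$.
\item The number of $\gamma\in\Gamma(x)$ with $\operatorname{rank}(\gamma-1)\ge2$ and $\m\mid\ee_2(x_f^{-1}\gamma x_f)$ is $\ll e^{CR}\N\m^{-1/2+\epsilon}\delta_0(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a fixed integer $N_0$, the matrix $Y=N_0(\gamma-1)$ is integral. Its entries lie in $\dd$ if $\dd\mid\ee_1$, and its $2\times2$ minors lie in $\m$ if $\m\mid\ee_2$. In every embedding, $|Y_{ij}|\le e^{CR}t_i/t_j$. Put $y_{ij}=(e^{CR}t_i/t_j)^d$. By a packing argument, the range of $Y_{ij}$ contains $O(1+y_{ij}/\N\dd)$ elements of any residue class modulo $\dd$, and $O(y_{ij}/\N\dd)$ nonzero elements of $\dd$. Also $\prod_{i,j}(1+y_{ij})\ll e^{CR}\delta_0(t)$.

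(1) There is no nonzero $Y$ unless $y_{1n}\gg\N\dd$, which settles the case $n=1$. In general the count is
\[
\ll e^{CR}\delta_0(t)\prod_{i<j}\min(y_{ij},\N\dd)^{-1}.
\]
Every minimum is $\gg1$. The one for $(1,n)$ is $\gg\N\dd$. For each $1<j<n$, so is the product of those for $(1,j)$ and $(j,n)$, because $y_{1j}y_{jn}\ge y_{1n}$.

(2) Some minor $Y_{ij}Y_{kl}-Y_{il}Y_{kj}$ is a nonzero element of $\m$. Then $y_{ij}y_{kl}\gg\N\m$, and we may assume that $y_{ij}\gg\N\m^{1/2}$. The matrices in which one of these four entries is nonzero and divisible by a divisor of $\m$ of norm $\ge\N\m^{1/2}$ make an acceptable contribution. They include all those with $Y_{kl}=0$. For the rest, $\N(\m,Y_{kl})<\N\m^{1/2}$. The other entries then determine $Y_{ij}$ modulo an ideal of norm $\ge\N\m^{1/2}$, which leaves $O(y_{ij}\N\m^{-1/2})$ choices.
\end{proof}

\subsection{Proof of Proposition \ref{geom}}
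The distribution $J$ is invariant under conjugation by $\K$. The $\K_f$-average of $\varepsilon_\q$ is the function $\Fix_\q^*(y)$ that counts the primitive vectors modulo $\q$ fixed by $y$. The number of all fixed vectors is
\[
\Fix_\q=\sum_{\dd\mid\q}\Fix^*_\dd=\prod_i\N(\q,\ee_i)\le\N\q^{n-1}\sum_{\dd\mid\q}\N\dd\,\mathbf 1_{\dd\mid\ee_1}.
\]
The first assertion now follows from Lemmas \ref{trunc} and \ref{count}(1). For the other two we treat $\Fix_\q$ and then apply M\"obius inversion.

\emph{The case $n\ge3$.} Let $\mathbf 1_{\dd,\m}$ be the indicator function of the conditions $\dd\mid\ee_1$, $\m\mid\ee_2$. Then
\begin{equation}\label{Fix}
\Fix_\q=\N\q^{n-1}\sum_{\dd\mid\q}\varphi_1(\dd)\mathbf 1_{\dd,\q}+\Fix_\q\mathbf 1_{\q\nmid\ee_2}.
\end{equation}
The last function vanishes on the conjugates of any $\gamma$ with $\operatorname{rank}(\gamma-1)\le1$. It is at most $\N\q^{n-2}\sum_{\dd,\m\mid\q}\N\dd\,\N\m\,\mathbf 1_{\dd,\m}$. By Lemma \ref{count}, its density is at most
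\[
\N\q^{n-2+\epsilon}\max_{\dd,\m\mid\q}\N\dd\,\N\m\min(\N\dd^{-2},\N\m^{-1/2})\le\N\q^{n-5/4+\epsilon},
\]
so its contribution is negligible. For the first term of \eqref{Fix}, it is enough to show that, uniformly in $\m$,
\begin{equation}\label{unif}
J^\flat(\mathbf 1_{\dd,\m})\ll e^{CR}\N\dd^{1-n+\epsilon}\|f\|_*,
\end{equation}
since $\sum_{\dd\mid\q}\N\dd^{2-n+\epsilon}$ is bounded on average.

If $\N\m\ll\N\dd^{3n}$, then \eqref{unif} follows from Lemmas \ref{trunc} and \ref{count}(1). Suppose next that $\N\m\asymp\N\m'\gg\N\dd^{3n}$. The difference $\mathbf 1_{\dd,\m}-\mathbf 1_{\dd,\m'}$ vanishes when $\operatorname{rank}(\gamma-1)\le1$. So Lemmas \ref{trunc} and \ref{count}(2) give
\[
J^\flat(\mathbf 1_{\dd,\m})-J^\flat(\mathbf 1_{\dd,\m'})\ll e^{CR}\N\m^{-1/3}\|f\|_* .
\]
Pass from $\m$ to an ideal $(2^j)$ of comparable norm, and decrease $j$ one step at a time until the norm is $\asymp\N\dd^{3n}$. The errors form a geometric series, and \eqref{unif} follows.

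\emph{The case $n=2$.} Let $P$ be the characteristic polynomial of $\gamma$. If $P(1)\ne0$, then $\Fix_\q\le|\N P(1)|\le e^{CR}$ on the relevant conjugates of $\gamma$. These classes are negligible by Lemma \ref{trunc}.

If $P(1)=0$, then $\Fix_\q=\N\q\sum_{\dd\mid\q}\varphi_1(\dd)\mathbf 1_{\dd\mid\ee_1}$ on the conjugates of $\gamma$. By \eqref{FL}, we may substitute this expression into $J_{\mathfrak o}$. If the second eigenvalue $u$ is not $1$, only the divisors $\dd$ of $u-1$ occur, and $\N\dd\le e^{CR}$. These classes contribute $O(e^{CR}\N\q\|f\|_*)$, which is negligible.

There remains the unipotent class. Rescaling the Haar measure multiplies $J^\flat$ and $\mathcal E^+$ by the same constant. So we may use the Iwasawa measure for which $F\backslash\A_F$ and $F^\times\backslash\A_F^1$ have volume one, and the split part carries the measure $d\log|t_1/t_2|_\A$. For $\K$-central $\Phi$, the nontrivial unipotent elements contribute the finite part at $s=1$ of
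\[
\int_{\A_F^\times}\Phi\begin{pmatrix}1&y\\0&1\end{pmatrix}|y|^s\,d^\times y,
\]
see \cite[\S6]{GJ}. Its residue is $\int_{\A_F}\Phi\big(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\big)dy$. For $\Phi=f\otimes\mathbf 1_{\dd\mid\ee_1}$, the integral is $\N\dd^{-s}$ times its value for $\dd=(1)$. Its finite part is therefore $\N\dd^{-1}(j_0-j_1\log\N\dd)$, where $j_0,j_1\ll e^{CR}\|f\|_*$ are the finite part and the residue for $\dd=(1)$.

Put $S(\q)=\sum_{\dd\mid\q}\varphi_1(\dd)/\N\dd$. A computation at each prime gives
\[
\sum_{\dd\mid\q}\frac{\varphi_1(\dd)}{\N\dd}\log\N\dd=S(\q)\Big(\frac12\log\N\q+O\Big(\sum_{\p\mid\q}\frac{\log\N\p}{\N\p}\Big)\Big).
\]
As $S\le d_2$, we conclude that $J^\flat(\Fix_\q)+\frac12j_1\N\q\,S(\q)\log\N\q$ is negligible.

On the other hand, the formula for induced traces and Poisson summation on the diagonal torus give
\[
\tfrac12\sum_{\dd\mid\q}\mathcal E^+(\dd)=\sum_{\gamma\text{ diagonal}}\int_{\A_F}(f\otimes\Fix_\q)\Big(\gamma\begin{pmatrix}1&y\\0&1\end{pmatrix}\Big)dy=j_1\N\q\,S(\q)+O(e^{CR}\N\q\|f\|_\infty).
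\]
Here the main term comes from $\gamma=1$; for the other $\gamma$ we used $\Fix_\q\le e^{CR}\N\q$. Hence $J^\flat(\Fix_\q)+\frac14\log\N\q\sum_{\dd\mid\q}\mathcal E^+(\dd)$ is negligible. So is the last sum by itself, and M\"obius inversion completes the proof.\qed

\section{Evaluating the Eisenstein contribution}\label{sec:Eis}

In this section $n\ge2$, and we assume Theorem \ref{ELM}(1) for all $\GL_m$ with $m<n$. Let $J_{\rm nc}(\q)$ be the spectral side of the trace formula for $f\otimes\varepsilon_\q$, with the cuspidal terms removed.

\begin{prop}\label{spec}
We have $J_{\rm nc}(\q)\ll e^{CR}\N\q^{n-1+\epsilon}\|f\|_*$. Moreover, $J_{\rm nc}(\q)-b^{-1}\mathcal E^+(\q)\log\N\q$ is negligible.
\end{prop}

\subsection{Trace norms}
Let $P_\tau$ denote the projection onto the $\K_\infty$-type $\tau$. It commutes with $\pi(f)$.

\begin{lemma}\label{trnorm}
There is a moderate function $m$, with $\|m\|_0\ll e^{CR}\|f\|_*$, which has the following property. If $\pi$ is unitary and is infinitesimally a subquotient of $I(\chi)$, and the entries of $\Re\nu$ lie in $[-n,n]$, then
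\[
\sum_\tau(\la\chi\ra+\|\tau\|)^{2\epsilon}\|\pi(f)P_\tau\|_{\tr}\le m(\chi).
\]
\end{lemma}

\begin{proof}
We first find a moderate $m_f$ with $\|\pi(f)\|_{\tr}\le m_f(\chi)$ and $\|m_f\|_0\ll e^{CR}\|f\|_A$.

Write $f(g)=\la L(g)\xi,\xi'\ra$ with $\|\xi\|^2=\|\xi'\|^2=\|f\|_A$. Choose $\phi,\phi'\in\mathcal H_{CR}$, bounded by $O(1)$, such that $\int\phi'(gx)\phi(x)\,dx=1$ on the support of $f$. Let $(e_i)$ be an orthonormal basis of smooth vectors in $L^2(G^1_\infty)$. Parseval's identity gives
\[
f(g)=\sum_i\int\phi'(gx)\overline{\la\xi',L(gx)e_i\ra}\;\phi(x)\la\xi,L(x)e_i\ra\,dx .
\]
Thus $f$ is a sum of convolutions of functions $u_j\in\mathcal H_{CR}$ with $\sum_j\|u_j\|_2^2\ll e^{CR}\|f\|_A$. Consequently $\|\pi(f)\|_{\tr}\le\sum_j\tr\pi(u_j*u_j^*)$.

Each of these traces is the trace of a compression of $I(\chi)(u_j*u_j^*)$, so it is at most the trace norm of that operator in the compact picture. On $\X_0$ the operator is positive, and its trace norm is its trace. Put $H=\sum_j\widehat{u_j*u_j^*}$. By \eqref{PP}, we may take
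\[
m_f(\delta,\nu)=Ce^{CR}\int_{i\h}H(\delta,\nu')(1+\|\nu-\nu'\|)^{-N}d\nu' .
\]
By \eqref{betapl} and the Plancherel formula, $\|m_f\|_0\ll e^{CR}\sum_j\|u_j\|_2^2$, as required.

By \eqref{Delta} and H\"older's inequality, a constant multiple of $m_f^{1-\epsilon}m_{\mathcal D*f}^\epsilon$ now satisfies the lemma.
\end{proof}

We put $m'(\chi)=m(\chi)\la\chi\ra^{-\epsilon}$. This function is moderate, and $\|m'\|_\epsilon\ll e^{CR}\|f\|_*$.

\subsection{Upper bounds}
By \cite[Corollary 1]{FLM1}, the spectral side is a finite linear combination of absolutely convergent expressions
\begin{equation}\label{FLM}
\sum_{\sigma\in\Pi_{\rm disc}(M)}\int_{i\fa_L^*}\tr\big(\Delta(\lambda)\,U\,I(\sigma_\lambda)(f\otimes\varepsilon_\q)\big)\,d\lambda .
\end{equation}
Here $M\subset L$ are Levi subgroups and $U$ is a unitary intertwining operator. The operator $\Delta(\lambda)$ is a product of unitary intertwining operators and of $\dim\fa_L^*$ logarithmic derivatives of rank one intertwining operators, which depend on linearly independent coordinates of $\lambda$. All these operators commute with $\K$.

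A rank one operator factors as $\mathsf n(s)\bigotimes_v\mathcal R_v(s)$, where the $\mathcal R_v$ are normalized by local $L$- and $\epsilon$-factors and are unitary on $i\R$. Restrict it to the vectors of type $\tau$ that are fixed by $K_1(\q)$. For any unit interval $I\subset i\R$ containing $it$, we have
\begin{align}
\int_I|\mathsf n'(s)|\,|ds|&\ll\log(2+|t|+\la\sigma_\infty\ra+\N\q),\label{TWN}\\
\int_I\|\mathcal R_v'(s)\|\,|ds|&\ll\begin{cases}\log\N(\q\mathfrak D_F)_v,&v<\infty,\\ \log(2+\|\tau\|),&v\mid\infty,\end{cases}\label{BD}
\end{align}
where $\mathfrak D_F$ is the different. The first bound is \cite[Proposition 5.5]{FLM3}, which builds on \cite{Mu}. The second is proved place by place in \cite[\S5]{FLM3}, from \cite[Theorem 1]{FLM2} and the appendix of \cite{MS}. It is uniform in $\sigma_v$, and hence, by twisting, in $I$.

It follows that the integral of $\|\Delta(\lambda)\|$ on this space, over the unit ball about $\lambda_0$, is $\ll\N\q^\epsilon(\la\sigma_{\lambda_0}\ra+\|\tau\|)^\epsilon$. We decompose the trace in \eqref{FLM} according to $\tau$. For each $\tau$, we bound the supremum of $\|I(\sigma_{\infty,\lambda})(f)P_\tau\|_{\tr}$ on a unit ball by \eqref{PP}, applied on $\fa_M^*$. We then sum over $\tau$ using Lemma \ref{trnorm}.

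By \cite{MW}, $\sigma$ is a subquotient of the representation induced from a real twist of a cuspidal $\sigma'=\otimes\sigma_i'$ on some $M'=\prod\GL_{n_i}\subset M$. The exponents of the twist are at most $(n-1)/2$ in absolute value, and each $\sigma'$ arises from $O(1)$ representations $\sigma$. Write $\q_i$ for the conductor of $\sigma_i'$. The restriction of an induced representation to $\K_f$ does not depend on the twist, so $I(\sigma_f)$ has at most $d_n(\q/\prod\q_i)$ independent $K_1(\q)$-fixed vectors. Since $m'$ is moderate, the contribution of $\sigma$ to \eqref{FLM} is
\[
\ll R^C\N\q^\epsilon\,d_n\Big(\q\big/\prod\q_i\Big)\int_{i\fa_{M'}^*}m'(\sigma'_\lambda)\,d\lambda .
\]
In $J_{\rm nc}$ we always have $M'\ne G$, so Lemma \ref{levi} applies. The terms with given $M'$ and $\q_i$ therefore contribute
\begin{equation}\label{crude}
\ll e^{CR}\N\q^\epsilon\|f\|_*\prod_i\N\q_i^{n_i},
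\end{equation}
and they vanish unless $\prod\q_i$ divides $\q$. This proves the first assertion of Proposition \ref{spec}.

If $n\ge3$, the terms with $\max n_i\le n-2$ are negligible by \eqref{crude}. They include the residual spectrum of $G$ and of $\GL_1\times\GL_{n-1}$. If $n=2$, the terms with $\q_1=\q_2$ are negligible, since $\sum_{\N\q\le X}\sum_{\q_1^2\mid\q}\N\q_1^2\ll X^{3/2}$. They include the residual spectrum and the term with $M\neq L=G$. Their share of $\mathcal E^+(\q)\log\N\q$ is negligible as well.

What remains comes from $M=L=\GL_1\times\GL_{n-1}$ and cuspidal $\sigma=\omega\otimes\pi'$, with $\omega\ne\pi'$. The Weyl group of $M$ has order $b$. In the coordinate $s=it$ used to define $\mathcal E$, this part of the spectral side \cite[II, Theorem 8.2]{A1} is
\begin{equation}\label{maxlevi}
-\frac1{2\pi b}\sum_\sigma\int_{i\R}\tr\big(\mathcal M(s)^{-1}\mathcal M'(s)\,I(\sigma_s)(f\otimes\varepsilon_\q)\big)\,|ds| .
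\end{equation}
Here $\mathcal M=\mathsf n\bigotimes\mathcal R_v$ is the standard operator from the upper to the lower triangular parabolic. With $\Lambda$ the product of the local $L$-factors over all places,
\[
\mathsf n(s)=\frac{\Lambda(1-s,\omega^{-1}\pi')}{\Lambda(1+s,\omega\widetilde\pi')},\qquad
\mathcal R_v(s)=\frac{\epsilon(s,\omega_v\widetilde\pi_v',\psi_v)L(1+s,\omega_v\widetilde\pi_v')}{L(s,\omega_v\widetilde\pi_v')}\mathcal M_v(s).
\]

\subsection{The intertwining operator on newvectors}
\begin{lemma}\label{new}
Let $v$ be finite. Suppose that $\omega_v$ is unramified and that $\pi_v'$ has conductor $\q_v$. On the line of $K_1(\q_v)$-fixed vectors,
\[
-\mathcal R_v^{-1}\mathcal R_v'=\log\N\q_v+(n-1)\log\N\mathfrak D_{F,v}.
\]
If $n=2$, the same holds with the roles of $\omega_v$ and $\pi_v'$ exchanged.
\end{lemma}

\begin{proof}
We drop $v$ and put $l=n-1$. It suffices to show that, between flat sections, $\mathcal M(s)$ acts on this line as a constant times $L(s,\omega\widetilde\pi')/L(1+s,\omega\widetilde\pi')$. For unramified $\pi'$ this is the Gindikin--Karpelevich formula.

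Otherwise let $\xi$ be the newvector of $\pi'$. Let $\Psi$ be the indicator function of the integral $l\times n$ matrices whose last row is congruent to $(0,\dots,0,1)$ modulo $\q$. For $\Re s$ large, the Godement section
\[
\phi(g)=\omega(\det g)|\det g|^{\frac{ls}n+\frac l2}\int_{\GL_l}\Psi\big(y\,(0,I_l)\,g\big)\,\omega(\det y)|\det y|^{s+\frac n2}\,\pi'(y)^{-1}\xi\,dy
\]
is a $K_1(\q)$-fixed vector of $I(\sigma_s)$. The vector
\[
\mathcal Z(s)=\int_{\GL_l}\Psi(0,y)\,\omega(\det y)|\det y|^{s+\frac{l-1}2}\,\pi'(y)^{-1}\xi\,dy
\]
is fixed by the Hecke subgroup of level $\q$ of $\GL_l$, so it is a multiple of $\xi$. Its pairing with the newvector of $\widetilde\pi'$ is a Godement--Jacquet integral of the newvector matrix coefficient. By Humphries \cite[Theorem 1.2]{Hum}, that integral is a nonzero constant times $L(s,\omega\widetilde\pi')$.

Now $\phi(1)=\mathcal Z(s+1)$. Also $(\mathcal M\phi)(1)=\int\phi\big(\begin{smallmatrix}1&0\\x&I_l\end{smallmatrix}\big)dx$, and the substitution $x\mapsto y^{-1}x$ shows that this is a nonzero constant times $\mathcal Z(s)$. The first claim follows. The second follows from it, because the normalized operators in the two directions are inverse to each other.
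\end{proof}

\subsection{End of the proof of Proposition \ref{spec}}
In \eqref{maxlevi}, write $\q=\q_1\q_2\ee$ with $\q_1=\q_\omega$ and $\q_2=\q_{\pi'}$. Call a prime $\p\mid\q$ \emph{good} if it does not divide $\q_1\ee$, or if $n=2$ and it does not divide $\q_2\ee$. Write $\q=\mathfrak g\,\mathfrak s$, where $\mathfrak g$ is the part supported on the good primes. We expand $\mathcal M^{-1}\mathcal M'$ as the sum of the logarithmic derivatives of its factors, and put
\[
\mathcal I(\sigma)=e^{CR}d_n(\ee)\int_\R m'(\sigma_{it})\,dt .
\]

By Lemma \ref{new}, the primes not dividing $\mathfrak s$ contribute the scalar $\log\N\mathfrak g+O(1)$ to $-\mathcal M^{-1}\mathcal M'$. Replacing this scalar by $\log\N\q$ produces the term of $b^{-1}\mathcal E^+(\q)\log\N\q$ attached to $\sigma$, with an error $O((1+\log\N\mathfrak s)\mathcal I(\sigma))$. By \eqref{BD}, \eqref{PP} and Lemma \ref{trnorm}, the same bound holds for the contribution of the primes dividing $\mathfrak s$ and of the archimedean places.

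For the factor $\mathsf n$ we do not use \eqref{TWN}. The function $\Lambda(1+s,\omega\widetilde\pi')$ is entire of finite order and has no zeros in $\Re s\ge0$ \cite{JS}. In the integral of its logarithmic derivative against $\widehat f(\sigma_s)$, we may therefore move the contour to $\Re s=1$. There the Euler product converges absolutely, so the logarithmic derivative is $O(\log(1+\la\sigma_s\ra))$, uniformly in the level. The numerator of $\mathsf n$ is treated in the same way, on $\Re s=-1$. By \eqref{PP} and Lemma \ref{trnorm}, the contribution of $\mathsf n$ is $O(\mathcal I(\sigma))$.

By Lemma \ref{levi}, the total error is $\ll e^{CR}\varrho(\q)\|f\|_*$, where
\[
\varrho(\q)=\sum_{\q_1\q_2\ee=\q}d_n(\ee)\,\N\q_1\N\q_2^{n-1}(1+\log\N\mathfrak s).
\]
A prime dividing $\mathfrak s$ exactly once divides $\ee$ or, if $n\ge3$, possibly $\q_1$. In either case it saves a factor $\N\p$. Hence
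\[
\varrho(\q)\ll\sum_{\mathfrak g\mathfrak s=\q}d_b(\mathfrak g)\N\mathfrak g^{n-1}\cdot\N\mathfrak s^{n-1+\epsilon}\prod_{\p\|\mathfrak s}\N\p^{-1}.
\]
The series $\sum_{\mathfrak s}\N\mathfrak s^{-1+\epsilon}\prod_{\p\|\mathfrak s}\N\p^{-1}$ converges, so $\varrho$ satisfies \eqref{negl}.\qed

\section{Proof of Theorem \ref{ELM}}
We argue by induction on $n$. When $n=1$ the trace formula is Poisson summation, and $J_{\rm nc}=0$.

Given $h\in\PW_R$, take $f$ from Theorem \ref{PW} and average it under conjugation by $\K_\infty$. Then $f(1)=\int h\pl$, and the trace formula reads
\[
(d_n\star\mathcal N(\cdot,h))(\q)=v_n\varphi_n(\q)\int h\pl+J^\flat(\varepsilon_\q)-J_{\rm nc}(\q).
\]
Insert Propositions \ref{geom} and \ref{spec}. The coefficient of $-\mathcal E^+(\q)\log\N\q$ is $1$ for $n\ge3$, and $\frac14+\frac12$ for $n=2$. Now convolve with the Dirichlet inverse of $d_n$. In doing so we may replace $\log\N\dd$ by $\log\N\q$ for $\dd\mid\q$, because $\mathcal E^+$ is negligible by Lemmas \ref{levi} and \ref{trnorm}. This proves both parts of the theorem, with $\|h\|_0^{1-\epsilon}\|h\|_k^\epsilon$ in place of $\|h\|_\epsilon$.

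To finish, we localize. Let $\phi$ be a radial Paley--Wiener function of type $1$ with integral $1$. For $\chi'=(\delta,\nu')\in\X_0$, let $h_{\chi'}\in\PW_{R+1}$ be the symmetrization of the function $h(\delta,\nu)\phi(\nu-\nu')$, supported on the orbit of $\delta$. With suitable bounded normalizing factors, $h=\sum_\delta\int h_{\chi'}\,d\nu'$, and
\[
\|h_{\chi'}\|_0^{1-\epsilon}\|h_{\chi'}\|_k^\epsilon\ll\beta(\chi')\la\chi'\ra^{k\epsilon}\int_{i\h}|h(\delta,\nu)|(1+\|\nu-\nu'\|)^{-N}d\nu .
\]
The sums defining $\mathcal N(\q,h)$ and $\mathcal E(\q,h)$ converge absolutely. We may therefore apply what we have proved to each $h_{\chi'}$ and integrate over $\chi'$. The integral of the last display is $O(\|h\|_{k\epsilon})$. Replacing $\epsilon$ by $\epsilon/k$ completes the proof.\qed

\end{document}
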